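\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\sO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lel}{Lel}

\title[Finiteness of non-collapsed singular spaces]{Finiteness of non-collapsed singular spaces with trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every projective variety with canonical singularities and trivial canonical class carries singular Ricci-flat metrics. We show that, in each dimension, the varieties admitting such a metric of volume one and bounded diameter have finitely many homeomorphism types, and that the Calabi-Yau varieties among them form a bounded family. No bound on the degree of a polarisation is assumed, and the varieties need not admit a smoothing or a crepant resolution.

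The proof rests on a local result: every non-collapsed $\mathrm{RCD}$ space that is Calabi-Yau in a natural metric sense is a normal complex space with canonical singularities. As a consequence, the finiteness problem for singular Calabi-Yau varieties is equivalent to a diameter estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and main result}

Varieties of Kodaira dimension zero are studied through their minimal models, which are usually singular. Greb, Kebekus and Peternell \cite{GKP} decomposed the tangent sheaf of such a model and proposed two classes of varieties as building blocks. Their proposal has since been confirmed.

\begin{thm}[Singular Beauville-Bogomolov decomposition, \cite{Dru, GGK, HP}]
A projective variety with canonical singularities and numerically trivial canonical class has a finite cover, \'etale in codimension one, which is a product of an Abelian variety, of Calabi-Yau varieties and of irreducible holomorphic-symplectic varieties. \qed
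\end{thm}

The fundamental groups are treated in \cite{FGSW}. The main remaining question is whether there are finitely many building blocks in each dimension. For Calabi-Yau threefolds this is a well-known conjecture of Yau.

\subsubsection*{Main result}

We call a normal projective variety $X$ \emph{$K$-trivial} if it has canonical singularities and $\omega_X \cong \sO_X$. By \cite{EGZ}, every positive real multiple of an ample class contains a unique positive current with bounded potentials that is a Ricci-flat K\"ahler form on $X_{\rm reg}$. We call these the \emph{Ricci-flat metrics} of $X$. Our main result answers the question above as long as these metrics do not collapse.

\begin{thm}[Finiteness of non-collapsed varieties]\label{main}
Fix $n \geq 2$ and $d > 0$. Consider the $K$-trivial varieties $X$ of dimension $n$ that have a Ricci-flat metric of volume one and diameter at most $d$.
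\begin{enumerate}
\item These varieties have only finitely many homeomorphism types.
\item Those with $H^2(X,\sO_X) = 0$ form a bounded family.
\end{enumerate}
\end{thm}

The first item applies to both classes of building blocks, with no condition on the second Betti number in the symplectic case. The second applies to all Calabi-Yau varieties of dimension at least three in the sense of \cite{GKP}. The class of the metric may be a very small multiple of an ample class of very large degree. The task is therefore to produce a line bundle of bounded degree from metric data.

We do not know how to remove the diameter bound, so the finiteness conjecture itself is not proved here. Section~\ref{sec:towards} states what remains to be done.

\subsubsection*{Other results}

Definition~\ref{def:CY} introduces \emph{Calabi-Yau spaces}. Roughly, these are non-collapsed metric spaces of non-negative Ricci curvature whose regular set is an open manifold with holonomy in $\mathrm{SU}(n)$. The definition asks for no complex structure, line bundle or potential at the singular points.

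\begin{thm}[Calabi-Yau spaces are analytic]\label{analytic}
Let $Z$ be a Calabi-Yau space, and let $\sO_Z$ be the sheaf of locally bounded functions that are holomorphic on the regular set. Then $(Z,\sO_Z)$ is a normal complex space with canonical singularities and trivial canonical sheaf. Near every point, the K\"ahler form has a Lipschitz, strictly plurisubharmonic potential.
\end{thm}

\subsubsection*{Earlier work}

For limits of polarised manifolds, analyticity is due to Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS}. Limits and deformation finiteness of non-collapsed K\"ahler \emph{manifolds} are the subject of the recent preprint \cite{HF}. We do not use it, and claim no novelty in the smooth case. The singular case does not reduce to the smooth one, since a $K$-trivial variety need not have a smoothing or a crepant resolution. That singular Ricci-flat metrics satisfy a synthetic Ricci bound was shown by Sz\'ekelyhidi \cite{Sze} under an approximation hypothesis, and by Guo-Song-Sturm \cite{GSS} in general.

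On the algebraic side, boundedness is known given a polarisation of bounded volume \cite{Bir}, and birational boundedness given suitable fibrations \cite{EFGMS}. For bounds on Picard and Hodge numbers see \cite{Xu}.

\subsubsection*{Outline of the paper}

Sections~\ref{sec:spaces} and \ref{sec:dirac} set up Calabi-Yau spaces and Hodge theory for their $(0,q)$-forms. Section~\ref{sec:cones} constructs holomorphic functions. No pseudoconvex neighbourhoods are available at that stage, so the $\db$-equation can only be solved approximately and on a smaller ball. We recover the lost domain with a Koszul complex, and then solve a Maurer-Cartan equation by iteration. This use of power series and Koszul complexes is borrowed from proofs of Grauert's direct image theorem \cite{FK} and from weighted integral formulas \cite{Ans}.

Theorem~\ref{analytic} is shown in Section~\ref{sec:analytic}, where potentials come from the vanishing of a Lelong number. Theorem~\ref{main} follows in Section~\ref{sec:main}.

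\subsubsection*{Global Convention}

We work over $\C$, assume $n \geq 2$, and write $dd^c = i\partial\db$. We pass to subsequences without changing notation.

\section{Calabi-Yau spaces}\label{sec:spaces}

\begin{defn}[Calabi-Yau space]\label{def:CY}
A \emph{Calabi-Yau space} is a complete metric space $Z$ with an open subset $R$ and complement $S$, such that the following holds.
\begin{enumerate}
\item With its $2n$-dimensional Hausdorff measure, $Z$ is an $\mathrm{RCD}(0,2n)$ space. No tangent cone is a half-space. There is $v>0$ with $\vol B(z,r) \geq v r^{2n}$ for all $z$ and all $r \leq 1$.
\item The set $R$ is an $n$-dimensional K\"ahler manifold $(g,J,\omega)$ with a parallel holomorphic $n$-form $\Omega$ of norm one, and $g$ locally induces the distance.
\item There is $\varepsilon>0$ such that the volume density is at most $1-\varepsilon$ on $S$.
\end{enumerate}
\end{defn}

We use the standard theory of such spaces. It includes Bishop-Gromov comparison, compactness, volume convergence and the cone property of tangent cones \cite{DG}, and the stability of the absence of boundary \cite{BNS}. It also includes the Sobolev and mean value inequalities, heat kernel bounds, and the interior Lipschitz estimate for functions with bounded Laplacian \cite{Jia}.

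\begin{thm}[Varieties are Calabi-Yau spaces, \cite{GSS, Sze}]\label{input}
Let $X$ be a $K$-trivial variety with a Ricci-flat metric. The metric completion of $X_{\rm reg}$ is homeomorphic to $X$, and is a Calabi-Yau space with $R = X_{\rm reg}$. \qed
\end{thm}

Here \cite{GSS} supplies the $\mathrm{RCD}$ property. Given that, the homeomorphism, the density gap and the absence of boundary are shown in \cite{Sze}.

\begin{prop}[Compactness and size of the singular set]\label{compact}
\leavevmode
\begin{enumerate}
\item A sequence of pointed Calabi-Yau spaces $Z_i$ with a common constant $v$ subconverges to a Calabi-Yau space $Z$. Compact subsets of $R$ embed into $R_i$, compatibly with this convergence, so that $(g_i,J_i,\Omega_i)$ converges smoothly.
\item The set $S$ has Hausdorff dimension at most $2n-4$. There are Lipschitz functions $0 \leq \chi_s \leq 1$, vanishing near $S$, such that $\chi_s \to 1$ on $R$ and $\nabla \chi_s \to 0$ in $L^p_{\rm loc}$ as $s \to 0$, for all $p<4$.
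\end{enumerate}
\end{prop}

\begin{proof}
Assume first that the $Z_i$ have a common $\varepsilon$, smaller than the constant in Anderson's regularity theorem \cite{And}. Let $z \in Z$ have density greater than $1-\varepsilon$. By volume convergence and comparison, all small balls near the approximating points have volume ratio greater than $1-\varepsilon$. These balls lie in $R_i$, and \cite{And} gives smooth convergence near $z$. This proves (1) in this case, and shows that limits of singular points are singular. In particular, tangent cones are Calabi-Yau spaces.

Let $z \in S$. Taking tangent cones repeatedly, we find a cone $\R^k \times C(Y)$ with singular set $\R^k \times \{o\}$, whose density is at least that of $z$. Here $Y$ is a closed Einstein manifold of dimension $m = 2n-k-1$, different from the unit sphere. The case $m=0$ is a half-space. If $m=1$ or $m=2$, the holonomy contains a non-trivial rotation of a single plane, or the map $-1$ on $\R^3$. Neither lies in $\mathrm{SU}(n)$. So $m \geq 3$, and no singular cone splits off $\R^{2n-3}$. The volume gap for Einstein manifolds \cite{And}, applied to $Y$, shows that $\varepsilon$ can be chosen to depend on $n$ only. This proves (1).

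By compactness, no ball of radius at most one centred in $S$ is close to a ball in a cone that splits off $\R^{2n-3}$. Quantitative stratification \cite{ABS} then bounds the volume of the $s$-neighbourhood of $S$ locally by $C_\eta s^{4-\eta}$, for all $\eta>0$. Taking $\chi_s = \min\{1,(d(\cdot,S)/s-1)_+\}$ gives (2).
\end{proof}

\begin{rem}[Removing the singular set]
By (2), locally bounded solutions and subsolutions of $\Delta f = -Cf$ on $R$ extend across $S$. Sections of $\sO_Z$, which we call \emph{holomorphic functions}, are therefore harmonic and locally Lipschitz. Applying this to locally constant functions shows that $R \cap U$ is connected for every connected open $U$.
\end{rem}

\begin{rem}[Transplanting]\label{transplant}
If $Z_i \to Z$, objects with compact support in $R$ can be moved to $Z_i$. If $Z$ is compact, a Lipschitz map $\Phi$ from $Z$ to a manifold can be moved as well. Restrict it to compact sets that exhaust $R$ slowly, extend by McShane's theorem in an ambient Euclidean space, and retract. The resulting maps $\Phi_i$ are uniformly Lipschitz, converge uniformly, and eventually agree with $\Phi$ on each compact subset of $R$.
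\end{rem}

\section{Hodge theory for $(0,q)$-forms}\label{sec:dirac}

Forms live on $R$, and derivatives are taken in the sense of distributions on $R$. Let $D = \db+\db^*$ act on $\bigoplus_q \Lambda^{0,q}$. Since $\Omega$ is parallel, $\sqrt2 D$ is the spin Dirac operator, and $2D^2 = \nabla^*\nabla$.

\begin{prop}[No boundary conditions along $S$]\label{esa}
The operator $D$ is essentially self-adjoint on smooth forms with compact support in $R$.
\end{prop}

\begin{proof}
Let $w \in L^2$ satisfy $\sqrt2 Dw = \pm i w$. We must show that $w=0$. The form $w$ is smooth, and
\begin{equation}\label{bochner}
\tfrac12 \Delta |w|^2 = |\nabla w|^2+|w|^2 .
\end{equation}
In any orthonormal frame, $|\nabla_1 w| \leq |w| + \sum_{j \geq 2} |\nabla_j w|$. The right side of \eqref{bochner} is thus at least $(1+\frac1{2n})\bigl|d|w|\bigr|^2$. It follows that $f = |w|^{1-1/2n}$ is subharmonic on $R$. Note that $f^p = |w|^2$ for a number $p>2$.

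Choose $1<q<p/2$ and set $\psi(t) = \min\{t^{p-1},t^{q-1}\}$, so that $t\psi' \geq (q-1)\psi$. Testing $\Delta f \geq 0$ against $\chi^2\psi(f)$, with $\chi$ compactly supported in $R$, gives
$$
\int \chi^2 \psi'(f)|\nabla f|^2 \leq C \int |\nabla \chi|^2 \min\{f^p,f^q\}.
$$
Take $\chi = \zeta\chi_s$, where $\zeta$ has bounded support. Since $2p/(p-q)<4$, H\"older's inequality shows that the contribution of $\nabla\chi_s$ tends to zero with $s$. Now let $\zeta \to 1$ with $\sup|\nabla\zeta| \to 0$. We find that $f$ is constant, and \eqref{bochner} gives $w=0$.
\end{proof}

The domain of $D$ therefore consists of all $w \in L^2$ with $Dw \in L^2$. It is also the $W^{1,2}$-closure of the test forms, and $\|\nabla w\|_2^2 = 2\|Dw\|_2^2$ there.

\begin{defn}[Twisted complexes]
A \emph{twist} is a Hermitian line bundle on $Z$ with locally Lipschitz unitary transition functions, together with an operator that reads $\db_A = \db + A\wedge$ in each frame. The $(0,1)$-forms $A$ are required to be $\db$-closed and locally bounded on $Z$. We write $D_A = \db_A+\db_A^*$ and $\Box = D_A^2$.
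\end{defn}

Locally, $D_A-D$ is bounded. Cutting off at infinity and using a partition of unity, we see that the minimal and maximal domains of $D_A$ agree. So $D_A$ is self-adjoint, and equals the Hodge-Dirac operator of the maximal $L^2$-complex of $\db_A$. In particular, $\Box$ preserves degrees and commutes with $\db_A$, and Bochner-Kodaira inequalities for test forms hold on the whole domain.

\begin{lem}[Local estimates]\label{local}
Let $B' \Subset B$ be concentric balls on which the twist is trivialised, and let $a = 1+\sup_B|A|$. With $C$ depending only on $n$, $v$ and the radii, we have
\begin{align}
\sup_{B'}|f| &\leq Ca^{n+1}\bigl(\|f\|_{L^2(B)}+\|D_Af\|_{L^{2n+2}(B)}\bigr), \label{est1}\\
\sup_{B'}|f| &\leq Ca^{n+1}\textstyle\sum_{j \leq n+1}\|D_A^jf\|_{L^2(B)}. \label{est2}
\end{align}
\end{lem}

\begin{proof}
Let $P_t$ be the heat semigroup of $Z$, and write $w_t = e^{-t\nabla^*\nabla}w$. Kato's inequality gives $|w_t| \leq P_t|w|$, and likewise $|Dw_t| \leq P_{t-s}|Dw_s|$. For a Lipschitz function $\varphi \geq 0$ of compact support,
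$$
\frac{d}{ds}\int (P_{t-s}\varphi)\,|w_s|^2 = -2\int (P_{t-s}\varphi)\,|\nabla w_s|^2 .
$$
Integrating and using Jensen's inequality, we obtain $t|Dw_t|^2 \leq CP_t|w|^2$. The heat kernel is at most $Ct^{-n}$ for $t \leq 1$. Hence
$$
(D+i)^{-1} = (D-i)\int_0^\infty e^{-t}e^{-tD^2}dt
$$
is bounded from $L^p$ to $L^q$ whenever $2 \leq p \leq q \leq \infty$ and $\frac1p-\frac1q<\frac1{2n}$. Applying this to a cut-off of $f$ gives
\begin{equation}\label{est0}
\|f\|_{L^q(B')} \leq C\bigl(\|D_Af\|_{L^p(B)}+a\|f\|_{L^p(B)}\bigr).
\end{equation}
Both claims follow after $n+1$ steps with $\frac1p-\frac1q = \frac1{2n+2}$.
\end{proof}

Let $Z_i \to Z$. Forms on $Z_i$ converge \emph{weakly} if their $L^2$-norms are bounded and they converge weakly on compact subsets of $R$. They converge \emph{strongly} if in addition their norms converge to the norm of the limit.

\begin{lem}[Spectral convergence]\label{conv}
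Suppose that twists on $Z_i$ are locally uniformly bounded, and converge in $L^2$ on compact subsets of $R$ to a twist on $Z$. Denote their operators by $D_i$.
\begin{enumerate}
\item If $f_i$ and $D_if_i$ are bounded in $L^2$, then $f_i$ subconverges to a form $f$, strongly on bounded sets, and $D_if_i \to D_Af$ weakly.
\item If $w_i \to w$ weakly, with supports in balls of fixed radius about the base points, then $h(D_i)w_i \to h(D_A)w$ strongly for every $h \in C_0(\R)$.
\end{enumerate}
\end{lem}

\begin{proof}
On compact subsets of $R$, item (1) is Rellich's theorem. By \eqref{est0} and volume convergence, no mass concentrates near $S$.

For (2), let $f_i = (D_i \pm i)^{-1}w_i$. By (1), $f_i \to (D_A \pm i)^{-1}w$ weakly. Further, $\|f_i\|^2 = |\operatorname{Im}\langle w_i,f_i\rangle|$ converges to the corresponding number on $Z$. The same holds if the $w_i$ converge strongly and have arbitrary support. Item (2) thus holds for products of resolvents, and these span a dense subspace of $C_0(\R)$.
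\end{proof}

\section{Holomorphic functions on spaces close to a cone}\label{sec:cones}

In this section, $V$ is a Calabi-Yau space that is a metric cone with vertex $o$, and $r = d(o,\cdot)$. On its regular set, $dd^c(r^2/2) = \omega$. Dilations are holomorphic. We fix a sequence $(Z_i,p_i) \to (V,o)$ and write $B_i(t) = B(p_i,t)$.

\subsection{Functions on the cone}

The first lemma is the peak section argument of \cite{DS}.

\begin{lem}[Separation of points]\label{separate}
Holomorphic functions on $V$ separate points. In particular, finitely many of them have generic rank $n$.
\end{lem}

\begin{proof}
Let $L_k$ be the trivial bundle with norm $|f|e^{-kr^2/4}$, and measure everything in the metric $kg$. By Bochner-Kodaira, $\Box \geq c>0$ on $(0,1)$-forms. For every test section $\sigma$ there is thus a holomorphic section $s$ with $\|s-\sigma\|_2 \leq C\|\db\sigma\|_2$. The functions $|s|$ and $|\nabla s|$ are locally bounded and satisfy $\Delta f \geq -Cf$ on the regular set \cite[Prop.~2.1]{DS}. By the mean value and Caccioppoli inequalities, their values at a point are bounded by $C$ times the $L^2$-norm of $s$ on the unit ball about it.

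Let $x \neq x'$ with $r(x) \geq r(x')$. Choose $k_j \to \infty$ such that $(V,k_jg,x)$ converges to a tangent cone $V'$, with radial function $r'$. On the regular set of $V'$, the bundles $L_{k_j}$ subconverge to $L_1' \otimes M$, where $L'_1$ is the analogous bundle on $V'$ and $M$ is unitary flat.

Given $\eta>0$, choose a function $\beta$ on the link of $V'$, supported in a compact smooth domain $W$ of the regular set, with $\|1-\beta\|_{W^{1,2}}<\eta$. By Dirichlet's theorem, some power $M^m|_W$ has a unitary frame whose connection form is smaller than $\eta$. Replacing $k_j$ by $mk_j$ replaces $M$ by $M^m$ and does not change the cone.

Multiply the section $1$ of $L_1'$ by this frame, by $\beta$ and by a radial cut-off. Transplanting to $V$ and correcting, we obtain a holomorphic section $s$ of $L_{k_j}$ such that $|s|$ is $C\eta$-close in $L^2$ to $e^{-d(x,\cdot)^2/4}$. For small $\eta$ and large $j$, the bounds above give $|s(x)| \geq 1/2$ and $|s(x')| \leq 1/4$. The underlying function separates $x$ from $x'$. The last claim follows from the constant rank theorem.
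\end{proof}

\subsection{Approximate solution of the $\db$-equation}

For the rest of this section, $\|\cdot\|$ is the supremum norm.

\begin{lem}[Approximate solutions on smaller balls]\label{approx}
Fix $t>0$. For every sufficiently small $\varepsilon>0$ and all large $i$, there is a linear operator $H$ of degree $-1$, from bounded forms on $B_i(4nt)$ to bounded forms on $B_i(t)$, such that
$$
\|Hw\| \leq \varepsilon^{-1/2n}\|w\| \quad\text{and}\quad \|w-\db Hw\| \leq \varepsilon\|w\|+\varepsilon^{-1/2n}\|\db w\|
$$
for all $(0,q)$-forms $w$ with $q \geq 1$ and $\db w$ bounded.
\end{lem}

\begin{proof}
Define $k$ by $\varepsilon = e^{-4nkt^2}$. Set $\varphi = k\,d(p_i,\cdot)^2$ and $\db_A = e^{-\varphi}\db e^{\varphi}$. The gradients of the distance functions converge weakly and have norm one, so Lemma~\ref{conv} applies. On $V$, Bochner-Kodaira gives $\Box \geq k$ in positive degrees. Let $T = 16n^2t^2$ and $K = \db_A^*\int_0^Te^{-\tau\Box}d\tau$, so that
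$$
1 = \db_AK+K\db_A+e^{-T\Box}.
$$

Let $y$ be a bounded form of pure positive degree, supported in $B_i(4nt)$. By Lemma~\ref{conv}(2), $\|e^{-T\Box/2}y\|_2 \leq 2e^{-kT/2}\|y\|_2$ for large $i$, uniformly in $y$. Estimate \eqref{est2} gives
$$
\sup_{B_i(2t)}|e^{-T\Box}y| \leq Ck^{n+1}e^{-kT/2}\|y\|.
$$
The form $Ky$ is a component of $f = D_A\int_0^Te^{-\tau\Box}y\,d\tau$. We have $\|f\|_2 \leq C\|y\|_2$ and $D_Af = y-e^{-T\Box}y$. By \eqref{est1}, $\sup_{B_i(t)}|Ky| \leq Ck^{2n+2}\|y\|$. The constants do not depend on $i$ or $k$.

Let $\chi$ be a Lipschitz cut-off, equal to one on $B_i(2nt)$ and supported in $B_i(4nt)$. Set $Hw = e^\varphi K(e^{-\varphi}\chi w)$. Then $\|H\| \leq Ck^{2n+2}e^{kt^2}$, and on $B_i(t)$ we have
$$
w-\db Hw-H\db w = e^\varphi K(e^{-\varphi}\db\chi\wedge w)+e^\varphi e^{-T\Box}(e^{-\varphi}\chi w).
$$
The right side is at most $Ck^{2n+2}e^{(1-4n^2)kt^2}\|w\|$. Since $4n^2-1>4n$, both claims hold for large $k$.
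\end{proof}

\subsection{Exact solutions}

\begin{prop}[Lifting of holomorphic functions]\label{lift}
Let $f$ be holomorphic on $V$, and let $\rho>0$. For large $i$ there are holomorphic functions on $B_i(\rho)$ that converge uniformly to $f$.
\end{prop}

The proof takes four steps.

\subsubsection*{Step 1 in the proof of Proposition~\ref{lift}: Setup}

Let $\lambda = 2(4n)^n$. By Lemma~\ref{separate}, there is a tuple $F^0$ of holomorphic functions that vanishes at $o$ and has no zero on $\{1 \leq r \leq \lambda\}$. Consider
$$
F = (F_1,\dots,F_N) := \bigl(f,\ \sqrt T\,F^0(\cdot/T)\bigr).
$$
Since $F^0$ is Lipschitz near $o$, we can choose first $s$ and then $T>\rho$ so large that $|F|<s/4$ on $B(o,\rho)$ and $|F|>3Ns$ on $\{T \leq r \leq \lambda T\}$.

By \cite{AH}, $F$ is a locally uniform limit of harmonic maps on $B_i(2\lambda T)$, which we also call $F$. On $B_i(\lambda T)$ they are uniformly Lipschitz. The forms $\db F$ tend to zero in $L^2_{\rm loc}$ and satisfy $D\db F=0$. By \eqref{est1}, $\|\db F\| \to 0$ on $B_i(\lambda T)$.

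Introduce even variables $w_1,\dots,w_N$ of degree $0$ and odd variables $e_1,\dots,e_N$ of degree $-1$. Let $\mathcal A$ be the graded-commutative algebra of series
$$
x = \sum x_{I,a}\,e_Iw^a \quad\text{with}\quad \|x\| := \sum \|x_{I,a}\|\,s^{|a|}<\infty ,
$$
whose coefficients are bounded $(0,*)$-forms on $B_i(\lambda T)$, and for which $\|\db x\|$ is also finite. Multiplication is bounded for this norm. Write $\partial_j = \partial/\partial e_j$, and consider the derivations of degree one
$$
\iota = \sum (F_j-w_j)\partial_j \quad\text{and}\quad \delta = \db+\iota .
$$
The norm of $\delta^2 = \sum \db F_j\,\partial_j$ tends to zero as $i \to \infty$.

\subsubsection*{Step 2 in the proof of Proposition~\ref{lift}: Solving without loss of domain}

We claim that there is a constant $C_1$ such that, for large $i$ and every $x \in \mathcal A$ of degree one, some $h \in \mathcal A$ of degree zero satisfies
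\begin{equation}\label{noloss}
\|h\| \leq C_1\|x\| \quad\text{and}\quad \|x-\delta h\| \leq \tfrac14\|x\|+C_1\|\delta x\|.
\end{equation}
In this step, the constants $C$ do not depend on $\varepsilon$ or $i$.

We first work on smaller balls. The part $x_j$ of $x$ with $j$ factors $e$ has form degree $j+1$, so $j \leq n-1$. Let $x_j$ be the highest part. Then $\db x_j$ is a part of $\delta x$. Apply Lemma~\ref{approx} to each coefficient, and set
$$
y = x_j-\db Hx_j, \qquad x' = x-\delta Hx_j-y = x-x_j-\iota Hx_j .
$$
The element $x'$ has fewer than $j$ factors $e$, and $\delta x' = \delta x-\delta^2Hx_j-\db x_j-\iota y$. With $m(x) = \varepsilon\|x\|+\|\delta x\|$, we obtain $\|y\|+m(x') \leq C\varepsilon^{-1/2n}m(x)$ for large $i$. After $n$ such steps nothing is left of $x$. This gives $h_0$ on $B_i(2T)$ with
$$
\|h_0\| \leq C\varepsilon^{-1/2}\|x\|, \qquad \|x-\delta h_0\| \leq C\varepsilon^{1/2}\|x\|+C\varepsilon^{-1/2}\|\delta x\| .
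$$

Near the complement of $B_i(T)$ we have $|F| \geq 2Ns$. There, the series
$$
\kappa = \frac{\sum \bar F_je_j}{|F|^2-\sum w_j\bar F_j}
$$
and $\db\kappa$ have uniformly bounded norm, and $\iota\kappa=1$. The element $\delta\kappa = 1+\db\kappa$ is invertible because $\db\kappa$ is nilpotent. Set $\beta = \kappa(\delta\kappa)^{-1}$. Since $\delta^2 \to 0$, we have $\|\delta\beta-1\| \to 0$.

Let $\chi$ be a cut-off, equal to one on $B_i(T)$ and supported in $B_i(2T)$. The element $z = (1-\chi)x-\db\chi\, h_0$ vanishes on $B_i(T)$, so $h = \chi h_0+\beta z$ is defined on all of $B_i(\lambda T)$. We compute
\begin{align*}
x-\delta h &= \chi(x-\delta h_0)+(1-\delta\beta)z+\beta\,\delta z,\\
\delta z &= (1-\chi)\delta x-\db\chi\,(x-\delta h_0).
\end{align*}
Choosing first $\varepsilon$ small and then $i$ large gives \eqref{noloss}.

\subsubsection*{Step 3 in the proof of Proposition~\ref{lift}: The Maurer-Cartan equation}

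For $u_1,\dots,u_N \in \mathcal A$ of degree zero, set $q_j = F_j-w_j+u_j$ and $Q = \db+\sum q_j\partial_j$. Let
$$
E_j := Qq_j = \db F_j+\delta u_j+\sum_k u_k\partial_ku_j .
$$
Then $Q^2 = \sum E_k\partial_k$. Applying this identity to $q_j$ gives
$$
\delta E_j = \sum_k (E_k\partial_ku_j-u_k\partial_kE_j), \quad\text{hence}\quad \|\delta E\| \leq C\|u\|\,\|E\| .
$$
Choose $h_j$ for $E_j$ as in \eqref{noloss}, and replace $u$ by $u-h$. The new error has norm at most $\bigl(\frac14+C\|u\|+C\|E\|\bigr)\|E\|$.

Start with $u=0$, where $E = \db F$. For large $i$, each step at least halves the error. The iteration therefore converges, together with its $\db$, to a solution of $E=0$ with $\|u\| \leq C\|\db F\|$.

\subsubsection*{Step 4 in the proof of Proposition~\ref{lift}: End of proof}

Write $q_j = g_j+\sum_k A_{jk}e_k+\cdots$, where $g(x,w) = F(x)-w+u^0(x,w)$. The part of $E_j=0$ without factors $e$ reads
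\begin{equation}\label{ideal}
\db g_j = \sum_k g_kA_{jk}.
\end{equation}
For regular $x \in B_i(\rho)$ and large $i$, the contraction principle gives a unique solution $w = \wt F(x)$ of $g(x,w)=0$ in the polydisc of radius $s/2$. It satisfies $|\wt F-F| \leq C\|u\|$.

The coefficients of $u^0$ have bounded $\db$. They are thus locally of class $W^{1,p}$ on $R_i$ for every finite $p$, with summable weighted norms. Hence so is $\wt F$. Apply $\db$ to $g(x,\wt F(x))=0$. Since $g$ is holomorphic in $w$, Equation~\eqref{ideal} gives $(\partial g/\partial w)\,\db\wt F=0$, and $\partial g/\partial w$ is close to $-1$. So $\wt F$ is holomorphic, and its first component converges to $f$. \qed

\section{Proof of Theorem~\ref{analytic}}\label{sec:analytic}

Fix $p \in Z$. Every sequence of scales tending to zero has a subsequence that gives a tangent cone. By Lemma~\ref{separate} and Proposition~\ref{lift}, there is thus $\rho_0>0$ with the following property. For \emph{every} $\rho \leq \rho_0$ there is a holomorphic map $F_\rho : B(p,2\rho) \to \C^{N(\rho)}$ of generic rank $n$, with
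$$
F_\rho(p)=0 \quad\text{and}\quad |F_\rho| \geq 1 \text{ on } \{d(p,\cdot)=\rho\}.
$$
Along some sequence $\rho \to 0$, we may also assume that $|dF_\rho| \leq C/\rho$ on $B(p,\rho)$.

We will use Shiffman's theorem \cite{Shi}: an analytic set of pure dimension $k$ extends across any closed set of vanishing $(2k-1)$-dimensional measure. We also use that holomorphic functions, plurisubharmonic functions and finite coverings on an $n$-dimensional complex manifold extend across closed sets of dimension less than $2n-2$.

\subsubsection*{Step 1: A proper map to a normal space}

Fix $\rho \leq \rho_0$. The map $F = F_\rho$ sends the component $U$ of $B(p,\rho) \cap \{|F|<1\}$ through $p$ properly to the unit ball. The set $\Sigma = F(S \cap U)$ is closed, has Hausdorff dimension at most $2n-4$, and its preimage has measure zero. By Remmert's theorem, $F(U) \setminus \Sigma$ is analytic of pure dimension $n$. Its closure $F(U)$ is then analytic as well. Composing with a finite linear projection and shrinking $U$, we may assume that $F: U \to \bB$ is a proper map onto a ball in $\C^n$. Define $\Sigma$ for this new map.

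The critical values of $F$ form an analytic subset of $\bB \setminus \Sigma$. Its divisorial part extends to a hypersurface $\Delta \subset \bB$. The remaining components and $\Sigma$ form a closed set $\Sigma'$ of dimension at most $2n-4$. Over $\bB \setminus (\Delta \cup \Sigma')$, the map $F$ is a finite covering, with total space $U^\circ$. It extends over $\bB \setminus \Delta$, and by \cite{GR} to a finite map $\nu : Y \to \bB$ with $Y$ normal. We view $U^\circ$ as an open set $Y^\circ \subset Y$.

A holomorphic function on an open part of $U^\circ$ extends across the complement of $U^\circ$ wherever it is locally bounded. Indeed, in $R$ this complement has dimension at most $2n-4$ away from a proper analytic subset. The same holds for $Y^\circ \subset Y$. Shrink $\bB$ so that $Y$ embeds into $\bB \times \C^M$. Extending the coordinates gives a proper holomorphic surjection
$$
G : U \to Y \quad\text{with}\quad G_*\sO_U = \sO_Y .
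$$
In particular, a holomorphic function defined near a fibre of $G$ is constant on that fibre, and the fibres are connected.

\subsubsection*{Step 2: The fibre through $p$ and the singularities of $Y$}

Let $y = G(p)$, and let $\rho'$ be the maximum of $d(p,\cdot)$ on $G^{-1}(y)$. If $\rho'>0$, then $F_{\rho'}$ is holomorphic near this fibre and not constant on it. Hence $G^{-1}(y) = \{p\}$ and $\sO_{Z,p} = \sO_{Y,y}$. After shrinking, $F^{-1}(0) = \{p\}$. As $\rho$ was arbitrary, $p$ is an isolated zero of every $F_\rho$.

Over $Y \setminus \nu^{-1}(\Sigma)$, the map $G$ is a proper modification by a manifold, and so an isomorphism in codimension one on $Y$. Thus $\Omega$ defines a nowhere vanishing form on $Y_{\rm reg}$ outside a closed set of dimension at most $2n-4$, and hence on all of $Y_{\rm reg}$. Since $U$ has finite volume, $\Omega$ extends holomorphically to a projective resolution $\mu : \wt Y \to Y$, chosen isomorphic over $Y_{\rm reg}$. So $Y$ has trivial canonical sheaf and canonical singularities. These are rational, cf.~\cite[Thm.~5.22]{KM98}.

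\subsubsection*{Step 3: Vanishing of the Lelong number}

The cut-offs $\chi_s$ show that the push-forward of $\omega$ under a proper holomorphic map is a closed positive current of bidimension $(n-1,n-1)$. Let $T = G_*\omega$. By monotonicity of Lelong ratios, along our sequence of scales,
$$
\Lel\bigl((F_\rho)_*\omega,0\bigr) \leq C\int_{B(p,\rho)}\omega\wedge(dd^c|F_\rho|^2)^{n-1} \leq C\rho^2 .
$$
The left side is at least the Lelong number of $T$ at $y$ with weight $\log|F_\rho|$. The components of $F_\rho$ lie in the maximal ideal of $\sO_{Y,y}$. By Demailly's comparison theorem \cite[Ch.~III, Thm.~7.1]{Dem}, that number is at least $\Lel(T,y)$. Therefore $\Lel(T,y)=0$.

Since $|\nu|$ is bounded below by a power of the distance to $y$, the same theorem gives $\Lel(F_*\omega,0)=0$.

\subsubsection*{Step 4: A Lipschitz potential}

Let $\psi$ be the pull-back to $\wt Y$ of a potential of $F_*\omega$. Vanishing of Lelong numbers is preserved under pull-back by maps of full generic rank \cite{Fav}. So the Lelong numbers of $\psi$ vanish on $E = \mu^{-1}(y)$.

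On $Y^\circ$ we have $\omega \leq dd^c\psi$. Extend $\omega$ by zero to a locally integrable form $\wt T$ on $\wt Y$. It is closed, by Federer's support theorem over $\Sigma' \setminus \Delta$ and by the Skoda-El Mir theorem over $\Delta$. Both $\wt T$ and $dd^c\psi-\wt T$ are thus closed positive currents without Lelong numbers on $E$. By regularisation \cite{Dem92}, carried out near $E$, both have non-negative degree on every curve in $E$. Their sum is exact, so these degrees vanish.

Since $Y$ has rational singularities, curves generate $H_2(E,\R)$, see \cite[Sect.~12.1]{KM92}. Hence $\wt T$ is exact near $E$. As $R^1\mu_*\sO_{\wt Y}=0$, we may shrink $Y$ and write $\wt T = dd^cu$, with $u$ plurisubharmonic.

The meromorphic map $R \cap U \dashrightarrow \wt Y$ is holomorphic outside codimension two. It pulls a holomorphic $n$-form back to $\Omega$, and is therefore locally biholomorphic where it is defined. So $dd^cu = \omega$ there, and $u$ extends to a smooth potential on $R \cap U$.

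Being plurisubharmonic on $\wt Y$, the function $u$ lies in $L^q_{\rm loc}$ for the measure $|\Omega|^2$ and all finite $q$. Its Laplacian on $R \cap U$ is constant. Caccioppoli's inequality with the cut-offs $\chi_s$ shows that $u \in W^{1,2}_{\rm loc}(U)$, and that the equation holds across $S$. Hence $u$ is locally Lipschitz.

\subsubsection*{Step 5: End of proof}

It remains to show that $G$ is injective. Let $K$ be any fibre, and let $x \in K$ be a point where $u|_K$ is maximal. Steps~1 and 2, applied at $x$, give maps $F_x$ and $G_x : U_x \to Y_x$ on a small neighbourhood $U_x \subset U$, with $F_x^{-1}(0) = \{x\}$. Since $G$ factors through $G_x$, we have $K \cap U_x = G_x^{-1}(A)$ for an analytic set $A \subset Y_x$.

As $F_x$ is Lipschitz, $w = u-c|F_x|^2$ is plurisubharmonic on $R \cap U_x$ for small $c>0$. Its restriction to $Y_x^\circ$ extends, by taking upper limits, to a plurisubharmonic function $\hat w$ on the normal space $Y_x$. At each point, $\hat w$ is at most the maximum of $w$ on the fibre of $G_x$. At $G_x(x)$ it equals $u(x)$. So $\hat w|_A$ has a strict maximum at $G_x(x)$, and this point is isolated in $A$. Then $x$ is isolated in the connected set $K$, and $K = \{x\}$.

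Thus $G$ is an isomorphism of ringed spaces. Since $G$ is Lipschitz, $u$ is strictly plurisubharmonic. This finishes the proof of Theorem~\ref{analytic}. \qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

All Calabi-Yau spaces in this section are compact. By Lemma~\ref{conv}, the untwisted operator $\Box$ has discrete spectrum. Its kernel consists of the parallel forms.

\subsection{The K\"ahler class}

\begin{lem}[A topological representative of $\omega$]\label{cech}
A compact Calabi-Yau space $Z$ is a K\"ahler space. There are a Lipschitz map $\Phi_0$ into the interior of a compact smooth domain $W$ in Euclidean space, a closed $2$-form $\eta$ on $W$, and a bounded $1$-form $\theta$, such that
$$
\omega = \Phi_0^*\eta+d\theta .
$$
Both $\Phi_0$ and $\theta$ are smooth on $R$.
\end{lem}

\begin{proof}
Let $u_j$ be local Lipschitz potentials. Since the singularities are rational, their differences are locally real parts of holomorphic functions. So $Z$ is K\"ahler \cite{Var}. Moreover, the bounded primitives $d^cu_j$ differ locally by differentials of smooth functions, and so define a \v Cech class in $H^2(Z,\R)$.

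Smooth functions on the complex space $Z$ are Lipschitz. Let $\Phi_0$ be an embedding by such functions. Its image is a neighbourhood retract, so the class of $\omega$ comes from a closed form $\eta$ on a neighbourhood $W$. The form $\omega-\Phi_0^*\eta$ has bounded local primitives with vanishing \v Cech class. A partition of unity glues them.
\end{proof}

\subsection{Rotating the complex structure}

Identify $2$-forms with skew endomorphisms, and let $\Pi$ be the $L^2$-projection onto parallel $2$-forms. If a real form $\Theta$ has non-degenerate projection $\tau = \Pi\Theta$, then
$$
J_\Theta := \tau(-\tau^2)^{-1/2}
$$
is a parallel orthogonal complex structure for which $\tau$ has type $(1,1)$. For this structure, $\Theta^{0,2}$ is orthogonal to all parallel forms.

A parallel orthogonal complex structure $J'$ close to $J$ equals $e^BJe^{-B}$, for a parallel form $B$ of type $(2,0)+(0,2)$. It thus has a parallel volume form, and $(Z,J')$ is again a Calabi-Yau space.

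\begin{prop}[Holomorphic two-forms do not jump]\label{nojump}
Let $Z_i \to Z$. Every parallel form of type $(2,0)+(0,2)$ on $Z$ is a limit of such forms on $Z_i$. The first non-zero eigenvalue of $\Box$ on $(0,2)$-forms of $Z_i$ is bounded away from zero.
\end{prop}

\begin{proof}
Let $a$ be a closed real $L^2$-form of degree two on $R_i$. Write $a^{0,2} = \Pi a^{0,2}+\db b$, where $\db^*b=0$. Since $b$ is a $W^{1,2}$-limit of test forms, we have $\int a\wedge d\bar b\wedge\omega_i^{n-2}=0$. Separating types gives $\|\db b\|_2^2 \leq C\|a^{1,1}\|_2\|\nabla b\|_2$. As $\|\nabla b\|_2^2 = 2\|\db b\|_2^2$, we obtain
\begin{equation}\label{types}
\|a^{0,2}-\Pi a^{0,2}\|_2 \leq C(n)\,\|a^{1,1}\|_2 .
\end{equation}

Now let $K$ be a parallel skew endomorphism on $Z$ that anticommutes with $J$. Decomposing by the eigenvalues of $K^2$, we may assume that $K^2=-1$ on a parallel subbundle $\mathcal E$ and that $K=0$ on $\mathcal E^\perp$. Let $J_\pm$ equal $\pm K$ on $\mathcal E$ and $J$ on $\mathcal E^\perp$. The holonomy acts on $\mathcal E$ through the compact symplectic group, and hence on $\mathcal E^\perp$ with determinant one. So $(Z,J_\pm)$ are Calabi-Yau spaces, and $\omega_+-\omega_- = 2K$.

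Apply Lemma~\ref{cech} to $\omega_\pm$. Transplant $\Phi_0$ and $\chi_s\theta$ to $Z_i$, with $s \to 0$ slowly. Since $d(\chi_s\theta) \to d\theta$ in $L^2$, we obtain closed forms $a_i$ that converge strongly to $K$. By \eqref{types}, the parallel forms $2\operatorname{Re}\Pi a_i^{0,2}$ converge to $K$.

Finally, unit eigenforms with non-zero eigenvalues tending to zero would subconverge, by Lemma~\ref{conv}, to a non-zero parallel $(0,2)$-form. It would be orthogonal to all limits of parallel forms, which is impossible by the first part.
\end{proof}

We will use Namikawa's criterion \cite{Nam}: a compact K\"ahler Moishezon space with rational singularities is projective.

\begin{prop}[Existence of projective rotations]\label{rotate}
There are parallel complex structures $J'$, arbitrarily close to $J$, for which $(Z,J')$ is projective.
\end{prop}

\begin{proof}
Use Lemma~\ref{cech}. By Dirichlet's theorem, there is a sequence of integers $k \to \infty$ and of Hermitian line bundles on $W$ with curvature forms $k\eta+\eta_k$, where $\eta_k \to 0$ uniformly. Pull them back and modify the connections by $k\theta$. We obtain bundles on $Z$ with bounded local connection forms and curvature $\Theta_k = k\omega+\Phi_0^*\eta_k$.

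Work with the complex structure $J_k = J_{\Theta_k}$, which satisfies $J_k-J = o(1/k)$. The forms $\Theta_k^{0,2}$ tend to zero uniformly, are $\db$-closed, and are orthogonal to parallel forms. By Proposition~\ref{nojump} for $(Z,J_k) \to (Z,J)$ and by \eqref{est1}, they have $\db$-primitives that tend to zero uniformly. Correcting the $(0,1)$-parts of the connections by these primitives gives twists.

Before the correction, the Bochner-Kodaira formula gives $\|D_Aw\|_2 \geq c\sqrt k\,\|w\|_2$ for test forms of type $(0,1)$. The correction changes $D_A$ by an operator of norm $o(1)$, so the estimate persists.

Rescale the metric by $k$ around a point of $R$. The twists converge to the standard bundle on $\C^n$. Cut off its sections $1,z_1,\dots,z_n$ at a large radius, transplant them, and correct them with the estimate just shown. We obtain solutions $s_0,\dots,s_n$ of $\db_As=0$. Locally on $R$ we have $A = \db h$ with $h$ continuous, and the functions $e^hs_j$ are holomorphic. The ratios $s_j/s_0$ are thus meromorphic on $R$, and are close to $z_j$ near the chosen point. Their graphs extend across $S \times \mathbb P^1$ by Shiffman's theorem. So $(Z,J_k)$ is Moishezon for large $k$, and hence projective.
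\end{proof}

\subsection{Polarisations of bounded degree}

\begin{thm}[Bounded polarisations]\label{bounded}
Given $n$ and $d$, there is a number $C$ with the following property. Every Calabi-Yau space of volume one and diameter at most $d$ has a parallel complex structure for which it is a $K$-trivial projective variety, with a globally generated line bundle $N$ satisfying $0<N^n \leq C$. If the space has no non-zero parallel $(2,0)$-form, the given complex structure will do.
\end{thm}

\begin{proof}
It suffices to show that every sequence $Z_i$ of such spaces has a subsequence for which the conclusion holds with a common constant. By volume comparison and Proposition~\ref{compact}, we may assume that $Z_i \to Z$.

\subsubsection*{Step 1: The limit}

Choose $J' = e^BJe^{-B}$ as in Proposition~\ref{rotate}. By Proposition~\ref{nojump}, $B$ lifts to $Z_i$. Rotating the $Z_i$ accordingly, we may assume that $Z$ is projective.

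A partition of unity gives $\omega = \xi+dd^c\varphi$, where $\xi$ is a smooth form on the variety $Z$ and $\varphi$ is Lipschitz. Choose an embedding $\Phi : Z \to \mathbb P^M$ with $\Phi^*\omega_{\rm FS} \geq \xi$. Multiply the metric of $L = \Phi^*\sO(1)$ by $e^{-\varphi}$. The curvature is then at least $\omega$, so $\Box \geq c>0$ on $L$-valued $(0,1)$-forms.

\subsubsection*{Step 2: A twist on $Z_i$}

Transplant $\Phi$ and $\varphi$ as in Remark~\ref{transplant}. The closed forms $\Theta_i = \Phi_i^*\omega_{\rm FS}$ are uniformly bounded, and converge on compact subsets of $R$ to the positive $(1,1)$-form $\Phi^*\omega_{\rm FS}$. So $\Theta_i^{0,2} \to 0$ in $L^p$ for all finite $p$.

Each eigenvalue of $\Pi\Theta_i^{1,1}$ is the average over $Z_i$ of the normalised trace of $\Theta_i^{1,1}$ on the corresponding parallel eigenbundle. These eigenvalues are therefore bounded below by a positive constant, and $J_{\Theta_i}-J_i \to 0$. Replace $J_i$ by $J_{\Theta_i}$. We still have $Z_i \to Z$. If $Z_i$ has no parallel $(2,0)$-form, neither this rotation nor that of Step~1 changes $J_i$.

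Now $\Theta_i^{0,2}$ is orthogonal to the kernel of $\Box$. By Proposition~\ref{nojump} and \eqref{est1}, its primitive $\db^*\Box^{-1}\Theta_i^{0,2}$ tends to zero uniformly. Use it to correct the $(0,1)$-part of the pull-back connection on $\Phi_i^*\sO(1)$, and multiply the metric by $e^{-\varphi_i}$. The resulting twists $\db_i$ converge to the twist $L$. By Lemma~\ref{conv}(1), their Laplacians are at least $c/2$ on $(0,1)$-forms for large $i$.

\subsubsection*{Step 3: A holomorphic map on $Z_i$}

Let $t_0,\dots,t_M$ be the pull-backs of the homogeneous coordinates under $\Phi_i$. The forms $\db_it_j$ tend to zero in $L^p$ for all finite $p$. Hence $y_j = \db_i^*\Box^{-1}\db_it_j$ tends to zero in $L^2$, and by \eqref{est1} uniformly. The sections $t_j-y_j$ are $\db_i$-closed, and at every point one of them has norm bounded below. Their ratios define a holomorphic map $\Psi_i : Z_i \to \mathbb P^M$, uniformly close to $\Phi_i$.

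Balls of a fixed radius are sent to bounded parts of affine charts, so the $\Psi_i$ are uniformly Lipschitz. For $N_i = \Psi_i^*\sO(1)$, the numbers $N_i^n$ are fixed multiples of $\int_{R_i}\Psi_i^*\omega_{\rm FS}^n$, and so are bounded. On compact subsets of $R$, the maps $\Psi_i$ converge smoothly to the embedding $\Phi$, so they are generically finite for large $i$. Thus $N_i^n>0$, and $Z_i$ is projective by Namikawa's criterion. It is $K$-trivial by Theorem~\ref{analytic}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

By \cite[Cor.~1.6]{Bir}, the $K$-trivial $n$-folds that carry a nef and big divisor of volume at most $C$ form a bounded family. A bounded family of complex projective varieties has finitely many homeomorphism types. Theorems~\ref{input} and \ref{bounded} therefore give (1).

If $H^2(X,\sO_X)=0$, then $X_{\rm reg}$ has no non-zero holomorphic $2$-form, by the Hodge duality of \cite[Sect.~6]{GKP}. Theorem~\ref{bounded} then applies with the given complex structure. Since $X$ is normal, the complex space of Theorem~\ref{analytic} is $X$ itself. This gives (2). \qed

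\section{Towards unconditional finiteness}\label{sec:towards}

Consider the $K$-trivial $n$-folds with $H^2(X,\sO_X)=0$. Call two of them \emph{deformation equivalent} if they are joined by a chain of flat projective families of such varieties over connected bases.

\begin{cor}[Finiteness is a diameter estimate]\label{equiv}
These varieties fall into finitely many deformation classes if and only if there is a number $d$ such that each class has a member with a Ricci-flat metric of volume one and diameter at most $d$.
\end{cor}

\begin{proof}
If there are finitely many classes, pick one metric in each. Its diameter is finite by Theorem~\ref{input}. Conversely, the chosen members form a bounded family by Theorem~\ref{main}. In a family of finite type, the fibres that are $K$-trivial with $H^2(\sO)=0$ form a constructible set, and so meet only finitely many classes.
\end{proof}

The freedom to deform cannot be dropped, since Ricci-flat metrics collapse near large complex structure limits. What is left of the finiteness conjecture for these varieties is the following.

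\begin{problem}[Non-collapsing]
Show that every deformation class as in Corollary~\ref{equiv} has a member with a Ricci-flat metric of volume one whose diameter is bounded in terms of the dimension.
\end{problem}

\end{document}
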